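# The classification of quasitriangular pointed Hopf algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Masuoka described the minimal quasitriangular pointed Hopf algebras generated by skew primitives, over an algebraically closed field of characteristic zero. We remove minimality and solve the isomorphism problem. We classify, together with their R-matrices, all finite-dimensional quasitriangular pointed Hopf algebras, and all quasitriangular Hopf algebras of any dimension that are generated by grouplikes and skew primitives. The group of grouplikes is arbitrary.

## 1. Introduction

The field $k$ is algebraically closed of characteristic zero. An *R-matrix* of a Hopf algebra $A$ is an invertible $R\in A\otimes A$ with
$$(\Delta\otimes \mathrm{id})R=R_{13}R_{23},\qquad (\mathrm{id}\otimes\Delta)R=R_{13}R_{12},\qquad R\Delta(a)=\Delta^{\rm op}(a)R .$$
The quasitriangular Hopf algebra $(A,R)$ is *minimal* if no proper Hopf subalgebra $A'$ has $R\in A'\otimes A'$. For pointed $A$, let $A^{\rm sp}$ be the Hopf subalgebra generated by grouplikes and skew primitives.

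**Previous results.** Radford [Ra] showed that minimal quasitriangular Hopf algebras are finite-dimensional quotients of Drinfeld doubles. Masuoka [Ma, Theorem 7.2] proved that a minimal pointed one with $A=A^{\rm sp}$ is an explicit quotient $D(\mathfrak B(W)\#kG)/\mathfrak a(T,Z,\zeta)$, with $G$ abelian. Angiono's later theorem [An] makes the hypothesis $A=A^{\rm sp}$ automatic there. This description of the minimal case is the best general result known to me.

Other results concern special classes:

- cocommutative Hopf algebras [Da];
- finite-dimensional triangular Hopf algebras [Ge, AEG, EG];
- bosonized quantum linear spaces [PV, Ne];
- small quantum groups [LO].

The papers [HL, BN] treat finite-dimensional *co*quasitriangular pointed Hopf algebras, which is a different problem.

**What is new.** Theorem 2.2 assumes neither minimality, nor that the group is abelian or finite, nor that the dimension is finite. It gives generators, relations, the R-matrix and a complete isomorphism invariant. It also proves the Andruskiewitsch–Schneider generation conjecture for quasitriangular Hopf algebras. Section 8 deduces the classification of factorizable pointed Hopf algebras and a finiteness theorem in each dimension.

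In infinite dimension we classify $(A^{\rm sp},R)$, which always contains the whole R-matrix. Example 8.5 shows that $A\ne A^{\rm sp}$ can occur there.

The algebras in the list are instances of Majid's double bosonization [Mj], which we reconstruct in the form needed. Their R-matrices come from a variant of Masuoka's gluing map $\zeta$. The main point is that there are no others.

## 2. The classification

The *first legs* of a tensor $t\in V\otimes V'$ are the vectors $(\mathrm{id}\otimes\theta)t$ with $\theta\in V'^*$. They form a finite-dimensional space. *Second legs* are defined similarly. We write $\mathfrak B(V)$ for the Nichols algebra of $V$, and
$$P_g=P_g(A)=\{y\in A:\Delta y=y\otimes1+g\otimes y\}.$$

### Groups

Let $\Gamma$ be a group and $R_0$ an R-matrix of $k\Gamma$. By [Da, Theorem 3], its first and second legs form group algebras $kG$ and $kF$, where $G,F$ are finite abelian normal subgroups. Conjugation by $F$ fixes $R_0$ and its second legs, hence its first legs. So $N=FG$ is finite, abelian and normal.

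For $\chi,\psi\in\widehat N$, let $e_\chi\in kN$ be the idempotent of $\chi$, and put
$$K_\chi=(\chi\otimes \mathrm{id})R_0,\quad L_\chi=(\mathrm{id}\otimes\chi^{-1})R_0,\quad M_\chi=K_\chi L_\chi^{-1},\quad \rho(\chi,\psi)=(\chi\otimes\psi)R_0 .$$
Then $K,L,M:\widehat N\to N$ are $\Gamma$-equivariant homomorphisms, and
$$\rho(\chi,\psi)=\psi(K_\chi)=\chi(L_\psi)^{-1},\qquad R_0=\sum_\chi e_\chi\otimes K_\chi=\sum_\psi L_\psi^{-1}\otimes e_\psi. \tag{1}$$
Thus $R_0$ amounts to the $\Gamma$-invariant bicharacter $\rho$. Put $N_0=\{M_\chi:\chi\in\widehat N\}$.

Call $\chi$ *transparent* if $K_\chi=L_\chi$. Equivalently, $\rho(\chi,\psi)\rho(\psi,\chi)=1$ for all $\psi$, or $\chi|_{N_0}=1$. A transparent $\chi$ is *even* or *odd* according as $\rho(\chi,\chi)$ is $1$ or $-1$.

Every $\Gamma$-module $V$ is the direct sum of its $N$-weight spaces $V^\chi$. It becomes a Yetter–Drinfeld module in two ways. The *$K$-grading* puts $V^\chi$ in degree $K_\chi$, and the *$L$-grading* puts it in degree $L_\chi$.

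In an algebra containing $\Gamma$, weights refer to conjugation. For $y$ of degree $g$ and $z$ of weight $\psi$, put
$$[y,z]_c=yz-\psi(g)zy .$$

### Lie algebras

A *transparent Lie algebra* is a $\Gamma$-module $\mathfrak g$ with only transparent weights, equipped with an equivariant bracket such that
$$[a,b]=-\rho(\chi,\psi)[b,a],\qquad [a,[b,d]]=[[a,b],d]+\rho(\chi,\psi)[b,[a,d]]$$
for $a\in\mathfrak g^\chi$, $b\in\mathfrak g^\psi$. It is a Lie colour algebra. Let $\mathfrak g_{\rm odd}$ be the sum of its odd weight spaces.

The enveloping algebra $U(\mathfrak g)$ is defined by $[a,b]_c=[a,b]$. The ordered monomials in a weight basis of $\mathfrak g$, with odd letters occurring at most once, form a basis of it [Sc]. Put
$$J=U(\mathfrak g)\#k\Gamma,\qquad \Delta a=a\otimes1+K_\chi\otimes a\quad(a\in\mathfrak g^\chi).$$
This Hopf algebra acts on $\mathfrak g$ by the adjoint action.

### The algebras

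Let $X$ be a finite-dimensional $J$-module with the $K$-grading, and assume $\dim\mathfrak B(X)<\infty$. Give $X^*$ the action $h\cdot\xi=\xi\circ S(h)$ and the $L$-grading.

Let $\mathfrak u(J,X)$ be generated by the algebras $J$, $\mathfrak B(X)$, $\mathfrak B(X^*)$, subject to
$$hv=(h_1\cdot v)h_2\qquad(h\in J,\ v\in X\oplus X^*), \tag{2}$$
$$[\xi,x]_c=\xi(x)(1-M_\psi)\qquad(\xi\in (X^*)^\lambda,\ x\in X^\psi). \tag{3}$$
Proposition 4.1 shows that it is a Hopf algebra with $x\in P_{K_\psi}$ and $\xi\in P_{L_\lambda}$. It also shows that
$$\langle \xi_n\cdots\xi_1,\ x_1\cdots x_n\rangle=(\xi_1\otimes\cdots\otimes\xi_n)\,\mathfrak S_n(x_1\otimes\cdots\otimes x_n) \tag{4}$$
defines a perfect graded pairing between $\mathfrak B(X^*)$ and $\mathfrak B(X)$. Here $\mathfrak S_n$ is the quantum symmetrizer. We write $(f^j)$, $(b_j)$ for homogeneous dual bases.

**Definition 2.1.** A *datum* $\mathcal D=(\Gamma,R_0,\mathfrak g,W,r)$ consists of:

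- a group $\Gamma$ and an R-matrix $R_0$ of $k\Gamma$;
- a transparent Lie algebra $\mathfrak g$;
- a finite-dimensional $J$-module $W$ with no transparent weights, such that $\dim\mathfrak B(W)<\infty$;
- an element $r\in\mathfrak g_{\rm odd}\otimes\mathfrak g_{\rm odd}$ that is $J$-invariant in $\mathfrak g\otimes\mathfrak g$.

An isomorphism of data consists of isomorphisms $\Gamma\to\Gamma'$, $\mathfrak g\to\mathfrak g'$, $W\to W'$ preserving $R_0$, the bracket, the actions and $r$.

The braiding of $W$ is diagonal, so Heckenberger's list [H2] decides whether $\dim\mathfrak B(W)<\infty$.

Given a datum, let $U\subset\mathfrak g$ be the space of first legs of $r$. Define $\zeta:U^*\to\mathfrak g$ by $\zeta(\eta)=(\eta\otimes \mathrm{id})r$, and put
$$X=W\oplus U,\qquad A(\mathcal D)=\mathfrak u(J,W).$$
Section 5 shows that there is a Hopf algebra map $p:\mathfrak u(J,X)\to A(\mathcal D)$ which is the identity on $J,W,W^*$, the inclusion into $\mathfrak g$ on $U$, and $\zeta$ on $U^*$. Using dual bases for this $X$, set
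$$R_{\mathcal D}=\sum_j\,(1\otimes p(b_j))\,R_0\,(p(f^j)\otimes1). \tag{5}$$

**Theorem 2.2.**

1. For every datum, $(A(\mathcal D),R_{\mathcal D})$ is a quasitriangular pointed Hopf algebra with group $\Gamma$. Multiplication gives a linear isomorphism
$$\mathfrak B(W^*)\otimes\mathfrak B(W)\otimes U(\mathfrak g)\otimes k\Gamma\ \cong\ A(\mathcal D).$$
2. Let $(A,R)$ be any quasitriangular pointed Hopf algebra. Then $R\in A^{\rm sp}\otimes A^{\rm sp}$, and $(A^{\rm sp},R)\cong(A(\mathcal D),R_{\mathcal D})$ for a canonically defined datum $\mathcal D$.
3. Isomorphisms $(A(\mathcal D),R_{\mathcal D})\to(A(\mathcal D'),R_{\mathcal D'})$ correspond bijectively to isomorphisms $\mathcal D\to\mathcal D'$.
4. If $\dim A<\infty$ in part 2, then $A=A^{\rm sp}$.

**Corollary 2.3.** Isomorphism classes of finite-dimensional quasitriangular pointed Hopf algebras $(A,R)$ correspond bijectively to isomorphism classes of tuples $(\Gamma,R_0,\mathfrak g,W,r)$, where:

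- $\Gamma$ is a finite group and $R_0$ is an R-matrix of $k\Gamma$;
- $\mathfrak g$ is a finite-dimensional $\Gamma$-module whose weights are transparent and odd;
- $W$ is a $\Gamma$-module with no transparent weights and $\dim\mathfrak B(W)<\infty$;
- $r\in(\mathfrak g\otimes\mathfrak g)^\Gamma$ is arbitrary.

Moreover, $\dim A=2^{\dim\mathfrak g}\,|\Gamma|\,(\dim\mathfrak B(W))^2$.

## 3. Tools

We use the following published results.

**(T1) Pointed Hopf algebras** ([Mo, Chapter 5], [AS1]). Let $A$ be pointed with group $\Gamma$. For the coradical filtration $(A_d)$ we have $\operatorname{gr}A=\mathcal S\#k\Gamma$. The space $\mathcal S(1)=\bigoplus_gP_g/k(1-g)$ generates a copy of $\mathfrak B(\mathcal S(1))$. The iterated coproducts $\mathcal S(n)\to\mathcal S(1)^{\otimes n}$ are injective.

A Hopf algebra map out of $A$ is injective if it is injective on every $P_g$. A bialgebra generated by a group $\Gamma$ of grouplikes and by elements of the spaces $P_g$, $g\in\Gamma$, is a pointed Hopf algebra with group $\Gamma$.

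**(T2) Nichols algebras** ([AS1], [Gr]). We have $\mathfrak B(V)=\bigoplus_n V^{\otimes n}/\ker\mathfrak S_n$. Bosonized Nichols algebras over groups are exactly the coradically graded pointed Hopf algebras generated in degrees $\le1$. The dual of a finite-dimensional one over an abelian group is again of this form.

If $c_{V',V}c_{V,V'}=\mathrm{id}$, then $\mathfrak B(V\oplus V')$ is the braided tensor product of $\mathfrak B(V)$ and $\mathfrak B(V')$. A line with braiding $1$ or $-1$ has Nichols algebra $k[x]$ or $k[x]/(x^2)$, respectively.

**(T3) Angiono** [An, Theorem 2]. A finite-dimensional pointed Hopf algebra with abelian group is generated by grouplikes and skew primitives.

**(T4) Masuoka** [Ma, Corollary 7.4]. If $B$ and $B^*$ are finite-dimensional, pointed, and generated by grouplikes and skew primitives, then both are bosonizations of Nichols algebras by abelian groups.

The generation hypothesis in (T4) is automatic. Indeed, $B/\operatorname{rad}B$ is commutative and the semisimple algebra $kG(B)$ embeds in it. So $G(B)$ is abelian, and likewise $G(B^*)$, and (T3) applies.

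**(T5) Heckenberger** [H1, Theorem 1]. Consider a rank two diagonal braiding with $q_{11},q_{22}\ne1$ roots of unity. Suppose that $q_{12}q_{21}=q_{11}^{a_{12}}=q_{22}^{a_{21}}$ with $-\operatorname{ord}q_{ii}<a_{ij}\le0$. If $a_{12}a_{21}\ge4$, its Nichols algebra is infinite-dimensional.

**(T6) Drinfeld and Radford** ([Dr], [Ra]). The first and second legs of an R-matrix form finite-dimensional Hopf subalgebras $H$ and $B$. The map $f\mapsto(\mathrm{id}\otimes f)R$ is a Hopf algebra isomorphism $B^{*\rm op}\to H$.

For a finite-dimensional Hopf algebra $\mathcal B$, the double $D=\mathcal B^{*\rm op}\otimes\mathcal B$ contains both factors as Hopf subalgebras. Its cross relations are
$$f_2(b_2)\,f_1b_1=f_1(b_1)\,b_2f_2 , \tag{6}$$
and the canonical element of $\mathcal B^{*\rm op}\otimes\mathcal B\subset D\otimes D$ is an R-matrix.

If $\mathcal B\subset A$ is a Hopf subalgebra containing $B$, then $fb\mapsto((\mathrm{id}\otimes f)R)\,b$ is a morphism of quasitriangular Hopf algebras $D\to A$. Relation (6) in $A$ is $\mathrm{id}\otimes f$ applied to $R\Delta(b)=\Delta^{\rm op}(b)R$.

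### Elementary identities

If $y$ has weight $\chi$, then $e_\psi y=ye_{\psi\chi^{-1}}$. So (1) gives
$$R_0(y\otimes1)=(y\otimes K_\chi)R_0,\qquad R_0(1\otimes y)=(L_\chi^{-1}\otimes y)R_0. \tag{7}$$
In particular, $R_0$ is an R-matrix of $J$, and hence so is $(R_0)_{21}^{-1}$.

If $y\in P_g$ and $z\in P_{g'}$ have weights $\chi,\psi$, with $g,g'\in N$, then expanding the products gives
$$\Delta[y,z]_c=[y,z]_c\otimes1+gg'\otimes[y,z]_c+\bigl(1-\psi(g)\chi(g')\bigr)\,yg'\otimes z. \tag{8}$$
By (1), $\psi(K_\chi)\chi(L_\psi)=1$. Hence $c^2=\mathrm{id}$ between any $K$-graded module and any $L$-graded module, and the last term of (8) vanishes for such pairs.

A module with only transparent weights is both $K$-graded and $L$-graded. By (T2), its Nichols algebra is defined by the relations $[a,b]_c=0$ and has the ordered monomial basis described above.

**Lemma 3.1.** Let $t\in V\otimes V'$ be an invariant tensor in a product of $J$-modules. Its first legs form a submodule $V_0$, and the contraction $V_0^*\to V'$ is injective and $J$-linear. Conversely, if $V_0$ is finite-dimensional, the tensor in $V_0\otimes V'$ of a $J$-linear map $V_0^*\to V'$ is invariant.

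*Proof.* Invariance gives
$$(1\otimes h)t=(S(h_1)\otimes1)\Delta(h_2)t=(S(h)\otimes1)t.$$
Since $S$ is bijective, $V_0$ is a submodule and contraction is $J$-linear. Injectivity holds by the definition of $V_0$. The converse follows from invariance of the coevaluation element of $V_0\otimes V_0^*$. ∎

**Lemma 3.2.** Let $J\to A$ be a Hopf algebra map, injective on $\Gamma$, and let $J$ act on $A$ by the adjoint action. Define
$$\Psi:A\otimes A\to A\otimes A,\qquad \Psi(b\otimes f)=(1\otimes b)R_0(f\otimes1).$$
Then $\Theta\in A\otimes A$ is $J$-invariant if and only if $\Psi(\Theta)\Delta(h)=\Delta^{\rm op}(h)\Psi(\Theta)$ for all $h\in J$.

*Proof.* The commutative algebra $kN\otimes kN$ acts on $A\otimes A$ by left multiplication on the first factor and right multiplication on the second. The map $\Psi$ is the flip followed by the action of $R_0$, so it is bijective. It is also $\Gamma$-equivariant. This settles the conditions for $h\in\Gamma$.

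We may therefore assume that $\Theta$ is $\Gamma$-invariant. It is then a sum of terms $b\otimes f$ with weights $\beta,\beta^{-1}$. Let $a\in\mathfrak g^\chi$ and $K=K_\chi=L_\chi$. By (7),
$$\begin{aligned}
(1\otimes a)\Psi(b\otimes f)-\Psi(b\otimes f)(K\otimes a)&=\Psi\bigl((ab-\beta(K)ba)\otimes f\bigr),\\
(a\otimes K)\Psi(b\otimes f)-\Psi(b\otimes f)(a\otimes1)&=\Psi\bigl(\beta(K)b\otimes(af-\beta(K)^{-1}fa)\bigr).
\end{aligned}$$
The adjoint action of $a$ is $[a,-]_c$. Adding the two lines gives
$$\Delta^{\rm op}(a)\Psi(\Theta)-\Psi(\Theta)\Delta(a)=\Psi(a\cdot\Theta).$$
The lemma follows. ∎

The next proof excludes an element by exhibiting an infinite rank two Nichols algebra, a method used in [AS2] and [An].

**Lemma 3.3.** If $X$ is a $J$-module with $\dim\mathfrak B(X)<\infty$, then $\mathfrak g_{\rm odd}$ acts as zero on $X$ and $X^*$.

*Proof.* Suppose that $x'=a\cdot x\ne0$, where $x\in X^\psi$, $a\in\mathfrak g^\chi$ and $\chi$ is odd. The weights $\psi$ and $\chi\psi$ of $x$ and $x'$ differ. With $q=\rho(\psi,\psi)$, the braiding on $kx\oplus kx'$ has
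$$q_{11}=q,\qquad q_{22}=-q,\qquad q_{12}q_{21}=q^2.$$
Finite dimensionality forces $q\ne\pm1$. So the orders $n,n'$ of $q,-q$ are at least $3$, and if one is $3$ the other is $6$. Thus $(n-2)(n'-2)\ge4$. This contradicts (T5), with $a_{12}=2-n$ and $a_{21}=2-n'$.

The assertion for $X^*$ follows from $S(a)=-K_\chi^{-1}a$. ∎

## 4. Double bosonization

**Proposition 4.1.** Let $X$ be a $J$-module with $\dim\mathfrak B(X)<\infty$. Then the pairing (4) is well defined and perfect, and multiplication
$$\mathfrak B(X^*)\otimes\mathfrak B(X)\otimes J\to\mathfrak u(J,X)$$
is bijective. The algebra $\mathfrak u(J,X)$ is a pointed Hopf algebra with R-matrix $R_X=\Psi(\sum_jb_j\otimes f^j)$.

*Proof.* **Step 1: the part over $N$.** Let $\mathcal B=\mathfrak B(X)\#kN$, and let $D$ be its double as in (T6).

For $\lambda\in\widehat N$, let $\ell_\lambda$ be the character of $\mathcal B$ that kills $X$ and equals $\lambda^{-1}$ on $N$. Regard $\xi\in X^*$ as the functional on $\mathcal B$ with $\xi(xn)=\xi(x)$ for $x\in X$, $n\in N$, vanishing in all other degrees.

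Let $\xi$ have weight $\lambda$. In $\mathcal B^{*\rm op}$,
$$\Delta\xi=\xi\otimes1+\ell_\lambda\otimes\xi,\qquad \ell_\mu\xi\ell_\mu^{-1}=\lambda(L_\mu)\xi .$$
By (T2), $\mathcal B^{*\rm op}=\mathfrak B(X^*)\#k\{\ell_\mu\}$. Here $\mathfrak B(X^*)$ consists of the right coinvariants, that is, the functionals with $f(bn)=f(b)$ for all $n\in N$.

These functionals pair perfectly with $\mathfrak B(X)$. The pairing is (4), because the $(1,\dots,1)$-component of the iterated braided coproduct is $\mathfrak S_n$. Moreover, $(\ell_\psi^{-1}f)(bn)=\psi(n)f(b)$ for $f\in\mathfrak B(X^*)$, $b\in\mathfrak B(X)$. So the canonical R-matrix of $D$ is
$$\sum_{j,\psi}\ell_\psi^{-1}f^j\otimes b_je_\psi .$$

For $x\in X^\psi$ and $n\in N$, relation (6) gives
$$\ell_\mu n=n\ell_\mu,\qquad \ell_\mu x\ell_\mu^{-1}=\psi(L_\mu)x,\qquad n\xi n^{-1}=\lambda(n)\xi,$$
$$\xi x-\psi(L_\lambda)x\xi=\xi(x)(1-\ell_\lambda K_\psi).$$
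Thus the grouplikes $\ell_\mu L_\mu^{-1}$ are central. Setting them equal to $1$ gives a quasitriangular Hopf algebra
$$\mathfrak u_0\cong\mathfrak B(X^*)\otimes\mathfrak B(X)\otimes kN .$$
In $\mathfrak u_0$, relation (3) holds and the R-matrix is $\Psi(\sum_jb_j\otimes f^j)$. This step used only the $N$-module structure of $X$.

**Step 2: adjoining $J$.** Let $C$ be generated by the algebras $\mathfrak B(X^*)$, $\mathfrak B(X)$ and $kN_0$, subject to (3) and $nv=(n\cdot v)n$ for $n\in N_0$, $v\in X\oplus X^*$. Multiplication $\mathfrak B(X^*)\otimes\mathfrak B(X)\otimes kN_0\to C$ is onto by these relations. It is injective because $C$ maps to $\mathfrak u_0$.

Let $J$ act on $kN_0$ by the adjoint action. Then $\mathfrak g$ acts as zero on $kN_0$, since transparent characters are trivial on $N_0$. We check that the relations of $C$ span a $J$-submodule of the tensor algebra on $X^*\oplus X\oplus kN_0$.

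- The braiding on $X\otimes X$ is induced by $R_0$. Those on $X^*\otimes X^*$ and $X^*\otimes X$ are induced by $(R_0)_{21}^{-1}$. All are $J$-linear. So the Nichols relations are stable, and the left side of (3) is $J$-linear in $\xi\otimes x$.
- The right side of (3) is $J$-linear. Indeed, evaluation is $J$-linear, $M$ is $\Gamma$-equivariant, and $M_{\chi\psi}=M_\psi$ for transparent $\chi$.
- The remaining relations are stable because $\Gamma$ normalizes $N_0$ and $\mathfrak g$ commutes with $N_0$.

Hence $C$ is a $J$-module algebra. In $C\#J$, the elements $z_n=n^{-1}\#n$ with $n\in N_0$ commute with $C$ and $\mathfrak g$, and are permuted by $\Gamma$. The ideal generated by all $z_n-1$ is therefore spanned by the elements $cn\#h-c\#nh$. The quotient is
$$C\otimes_{kN_0}J=\mathfrak B(X^*)\otimes\mathfrak B(X)\otimes J,$$
and it has exactly the presentation of $\mathfrak u(J,X)$.

The proposed coproduct respects the relations coming from the Hopf algebras $J$ and $\mathfrak u_0$. It respects (2) for $h\in\Gamma$ by equivariance of $K$ and $L$, and for $h\in\mathfrak g$ by (8). By (T1) we obtain a pointed Hopf algebra with group $\Gamma$.

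**Step 3: the R-matrix.** By Step 1, it remains to prove $R_X\Delta(h)=\Delta^{\rm op}(h)R_X$ for $h\in J$. The pairing (4) is $J$-linear, being composed of quantum symmetrizers and nested evaluations. Hence $\sum_jb_j\otimes f^j$ is invariant, and Lemma 3.2 applies. ∎

## 5. Proof of Theorem 2.2(1)

Let $\mathcal D$ be a datum. By Lemma 3.1, $U$ is a $J$-module and $\zeta$ is injective and $J$-linear. The weights of $U$ are odd, so $X=W\oplus U$ has a finite-dimensional Nichols algebra by (T2).

We check that $p$ is well defined. It is $J$-linear on $X\oplus X^*$, so it respects (2). The right side of (3) vanishes if $\xi\in U^*$ or $x\in U$. Hence, by (T2), the remaining relations involving $U$ or $U^*$ are equivalent to
$$[v,v']_c=0\qquad(v\in U\oplus U^*,\ v'\in X\oplus X^*).$$
Since $p(v)\in\mathfrak g_{\rm odd}$, Lemma 3.3 gives $[p(v),p(v')]_c=p\bigl(p(v)\cdot v'\bigr)=0$.

So $p$ is a surjective algebra map. It respects coproducts on generators, since $K$ and $L$ agree on transparent weights. Hence $R_{\mathcal D}=(p\otimes p)R_X$ is an R-matrix. Together with Proposition 4.1 for $W$, this proves part 1. ∎

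We record two further properties.

**Lemma 5.1.** Put $Y=W^*\oplus W\oplus\mathfrak g$, and let $Y_g$ be its component of degree $g$.

(a) $P_g(A(\mathcal D))=k(1-g)\oplus Y_g$.

(b) The map $p$ is injective on $\mathfrak B(X^*)\#kN$ and on $\mathfrak B(X)\#kN$. The first legs of $R_{\mathcal D}$ form $p(\mathfrak B(X^*)\#kG)$, and its second legs form $p(\mathfrak B(X)\#kF)$.

*Proof.* (a) By part 1, $Y\cap k\Gamma=0$. So by (T1) and (T2), $\operatorname{gr}A(\mathcal D)$ contains
$$\mathfrak B(Y)\#k\Gamma=\mathfrak B(W^*)\otimes\mathfrak B(W)\otimes\mathfrak B(\mathfrak g)\otimes k\Gamma .$$
Take the product basis of $A(\mathcal D)$ given by part 1, using homogeneous bases of the Nichols algebras and ordered monomials in $\mathfrak g$. A basis element of total degree $d$ lies in $A(\mathcal D)_d$, and its class in $\operatorname{gr}A(\mathcal D)$ is the corresponding basis element of the displayed space.

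These classes are linearly independent. Therefore $A(\mathcal D)_d$ is spanned by the basis elements of degree at most $d$. Hence $\operatorname{gr}A(\mathcal D)=\mathfrak B(Y)\#k\Gamma$, which gives (a).

(b) The map $p$ embeds each of $X$ and $X^*$ in $Y$, so (T1) gives injectivity. Write $R_0=\sum_sg_s\otimes h_s$ with $(g_s)$, $(h_s)$ bases of $kG$, $kF$. Then
$$R_{\mathcal D}=\sum_{j,s}g_s\,p(f^j)\otimes p(b_j)\,h_s,$$
and the two families of factors are bases of the stated spaces. ∎

## 6. Skew primitives in a quasitriangular Hopf algebra

Now let $(A,R)$ be any quasitriangular pointed Hopf algebra, and let $\Gamma=G(A)$.

### The group part of $R$

Let $H$ and $B$ be as in (T6). They are stable under conjugation by $\Gamma$, because $R$ commutes with every $\gamma\otimes\gamma$. Both are pointed and $H\cong B^{*\rm op}$. By (T4), they are bosonized Nichols algebras over abelian groups $G$ and $F$.

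Let $\pi_H:H\to kG$ and $\pi_B:B\to kF$ be the Hopf projections. Their kernels are the Jacobson radicals, so they are canonical and $\Gamma$-equivariant. We have
$$B=\mathfrak B(X)\#kF,\qquad X=\bigoplus_g\bigl(P_g(B)\cap\operatorname{rad}B\bigr), \tag{9}$$
and $X$ is $\Gamma$-stable.

The characters of $B$ all factor through $\pi_B$, and contraction with $R$ maps them bijectively onto $G$. The symmetric statement holds for $H$. Consequently
$$R_0:=(\pi_H\otimes\pi_B)R=(\mathrm{id}\otimes\pi_B)R=(\pi_H\otimes \mathrm{id})R,$$
and the legs of $R_0$ form $kG$ and $kF$. The element $R_0$ is invertible and $\Gamma$-invariant, and it inherits the two coproduct identities. So it is an R-matrix of $k\Gamma$, and the notation of Section 2 applies.

Replacing $R$ by $R_{21}^{-1}$ interchanges $H$ with $B$, and $K$ with $L$.

### The key lemma

**Lemma 6.1.** Let $y\in P_g\setminus k\Gamma$. Then $g\in F\cup G$. If $y$ has weight $\chi$, then:

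(a) $g\ne K_\chi$ implies $y\in H$, and $g\ne L_\chi$ implies $y\in B$;

(b) $y\in B$ implies $g=K_\chi$, and $y\in H$ implies $g=L_\chi$.

In particular, $g\in\{K_\chi,L_\chi\}$.

*Proof.* Put $H'=H+Hg$. The identity $R\Delta(y)=\Delta^{\rm op}(y)R$ reads
$$R(y\otimes1)-(y\otimes g)R=(1\otimes y)R-R(g\otimes y)\ \in\ H'\otimes A. \tag{10}$$

*Suppose that $y\in H'$.* We claim that $g\in G$, so that $y\in H$. Otherwise the subcoalgebras $H$ and $Hg$ share no grouplike, so their sum is direct. Write $y=y'+y''$ accordingly. The component of $\Delta y$ in $Hg\otimes H$ is zero, and it equals $y''\otimes1+g\otimes y'$. This forces $y\in k\Gamma$, a contradiction.

*Suppose that $y\notin H'$.* If $g\notin F$, then $B\cap gB=0$. Choose a functional $\theta$ equal to $\varepsilon$ on $B$ and zero on $gB$. Applying $\mathrm{id}\otimes\theta$ to (10) gives $y\in H'$, a contradiction. So $g\in F$, and the left side of (10) lies in $H'\otimes B$.

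If $y$ also has weight $\chi$, apply $\mathrm{id}\otimes\pi_B$ and use (7) to get
$$\bigl(y\otimes(K_\chi-g)\bigr)R_0\in H'\otimes kF .$$
Since $H'G=H'$, we may cancel $R_0$. As $y\notin H'$, we obtain $g=K_\chi$.

These two cases prove $g\in F\cup G$ and the first half of (a).

For (b), let $\psi\in\widehat N$ and $\tilde\psi=\psi\pi_B$, so that $(\mathrm{id}\otimes\tilde\psi)R=L_\psi^{-1}$. Apply $\mathrm{id}\otimes\tilde\psi\otimes \mathrm{id}\otimes\tilde\psi^{-1}$ to $(\mathrm{id}\otimes\Delta^{(2)})R=R_{14}R_{13}R_{12}$. The right side becomes
$$(L_\psi\otimes1)R(L_\psi^{-1}\otimes1)=(1\otimes L_\psi^{-1})R(1\otimes L_\psi).$$
Hence $\tilde\psi(b_1)\,b_2\,\tilde\psi^{-1}(b_3)=L_\psi^{-1}bL_\psi$ for all $b\in B$. For $b=y\in B$ this gives
$$\psi(g)y\equiv\chi(L_\psi)^{-1}y=\psi(K_\chi)y\pmod{k\Gamma}.$$
As $\psi$ is arbitrary, $g=K_\chi$.

The second halves of (a) and (b) follow on replacing $R$ by $R_{21}^{-1}$. ∎

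For $g\in N$, the space $P_g$ is $N$-stable. Write $P_g^\chi$ for its weight spaces, and define $\Gamma$-stable subspaces of $A$ by
$$\mathfrak g=\bigoplus_{K_\chi=L_\chi}P^\chi_{K_\chi},\qquad W=\bigoplus_{K_\chi\ne L_\chi}P^\chi_{K_\chi},\qquad W^-=\bigoplus_{K_\chi\ne L_\chi}P^\chi_{L_\chi}. \tag{11}$$
Each summand meets $k\Gamma$ trivially. Indeed, $P_g\cap k\Gamma=k(1-g)$ has trivial weight, and $K_1=L_1=1$. Lemma 6.1 now gives, for all $g\in\Gamma$,
$$P_g=k(1-g)\oplus W^-_g\oplus W_g\oplus\mathfrak g_g,\qquad W\subset B,\qquad W^-\subset H. \tag{12}$$

By Lemma 6.1(b), the grading of the space $X$ in (9) is the $K$-grading. Since $W\subset B$ has only nontrivial weights and $P_g(B)=k(1-g)\oplus X_g$, we get
$$X=W\oplus U,\qquad U=X\cap\mathfrak g. \tag{13}$$
As $\mathfrak B(X)$ is finite-dimensional, so is $\mathfrak B(W)$, and $U\subset\mathfrak g_{\rm odd}$.

By (8), $\mathfrak g$ is closed under $[\ ,\ ]_c$. It is therefore a transparent Lie algebra, and we have a Hopf algebra map $J=U(\mathfrak g)\#k\Gamma\to A$.

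## 7. Proof of Theorem 2.2(2)–(4)

### Part 2

We keep the notation of Section 6.

**Step 1: a map from the double.** By (T1), $\mathcal B=\mathfrak B(X)\#kN$ embeds in $A$, and it contains $B$. So (T6) gives a quasitriangular morphism $\phi:D\to A$. It sends $\ell_\lambda$ to $(\mathrm{id}\otimes\lambda^{-1}\pi_B)R=L_\lambda$. Hence it factors through the algebra $\mathfrak u_0$ from the proof of Proposition 4.1. In particular,
$$R=\Psi(\Theta),\qquad \Theta=\sum_jb_j\otimes\phi(f^j).$$

The map $\phi$ is injective on $\mathfrak B(X^*)$. Indeed, if $\phi(f)=0$, then $f$ vanishes on the second legs of $R$, and these include $\mathfrak B(X)$. So the first legs of $\Theta$ form exactly $\mathfrak B(X)$.

**Step 2: compatibility with $J$.** By Lemma 3.2, $\Theta$ is $J$-invariant. By Lemma 3.1, $\mathfrak B(X)$ is a $J$-submodule of $A$, and $\phi:\mathfrak B(X)^*\to A$ is $J$-linear.

For weight vectors $a\in\mathfrak g$ and $x\in X$, the element $[a,x]_c$ lies in $\mathfrak B(X)$ and is skew primitive by (8). So it lies in $X$. Thus $X$ is a $J$-module, $J$ preserves the $\mathbb N$-grading of $\mathfrak B(X)$, and $\phi|_{X^*}$ is $J$-linear.

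It follows that relation (2) holds in $A$. So $\phi$ extends to a quasitriangular morphism
$$\phi:(\mathfrak u(J,X),R_X)\to(A,R).$$

**Step 3: the datum.** The decomposition (13) is one of $J$-modules, since $\mathfrak g$ shifts weights by transparent characters. For $\xi\in X^*$ of weight $\lambda$, we have $\phi(\xi)\in P^\lambda_{L_\lambda}$. Hence
$$\phi(W^*)\subset W^-,\qquad \phi(U^*)\subset\mathfrak g_{\rm odd}.$$
Choose dual bases $(u_i)$, $(u^i)$ of $U$, $U^*$, and put
$$r=\sum_iu_i\otimes\phi(u^i).$$
By Lemma 3.1, $r$ is invariant. Thus $\mathcal D=(\Gamma,R_0,\mathfrak g,W,r)$ is a datum, and it depends on no choices. Since $\phi|_{U^*}$ is injective, the first legs of $r$ form $U$, and $\zeta=\phi|_{U^*}$.

**Step 4: the isomorphism.** Let $\iota:A(\mathcal D)\to A$ be the natural map $\mathfrak u(J,W)\to\mathfrak u(J,X)$ followed by $\phi$. Checking on generators gives $\phi=\iota\circ p$. Therefore $(\iota\otimes\iota)R_{\mathcal D}=R$.

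By Lemma 5.1(a) and (12), $\iota$ is injective on every $P_g$. So it is injective.

Its image lies in $A^{\rm sp}$ and contains $\Gamma$, $\mathfrak g$ and $W$. It also contains all first legs of $R$, hence $H\supset W^-$. By (12), the image is $A^{\rm sp}$. ∎

### Part 3

We first show that the construction above, applied to $(A(\mathcal D),R_{\mathcal D})$, returns $\mathcal D$.

By Lemma 5.1(b), $p$ identifies $\mathfrak B(W\oplus U)\#kF$ with $B$. Formula (5) gives $(\mathrm{id}\otimes\pi_B)R_{\mathcal D}=R_0$. By Lemma 5.1(a), the spaces (11) are the original $\mathfrak g$, $W$ and $W^*$. The bracket and the actions are recovered from commutators and conjugation. Finally, for $\eta\in U^*$, formula (5) gives $(\mathrm{id}\otimes\eta)R_{\mathcal D}=p(\eta)=\zeta(\eta)$. So $r$ is recovered too.

Since the construction is canonical, every isomorphism of quasitriangular Hopf algebras restricts to an isomorphism of data. This restriction determines it. Indeed, a vector $\xi\in(W^*)^{\psi^{-1}}$ is determined by the commutators
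$$[\xi,x]_c=\xi(x)(1-M_\psi)\qquad(x\in W^\psi), \tag{14}$$
because $M_\psi\ne1$.

Conversely, an isomorphism of data preserves the presentation and formula (5). So it induces an isomorphism of quasitriangular Hopf algebras. ∎

### Part 4

Write $\operatorname{gr}A=\mathcal S\#k\Gamma$. By Lemma 6.1, the $\Gamma$-grading of $\mathcal S(1)$ is supported in $N$. The embeddings $\mathcal S(n)\to\mathcal S(1)^{\otimes n}$ show that the same holds for $\mathcal S$.

Hence $\mathcal S\#kN$ is a finite-dimensional coradically graded pointed Hopf algebra with abelian group. By (T3), $\mathcal S$ is generated by $\mathcal S(1)$. So $\operatorname{gr}A$ is generated in degrees at most $1$, and $A=A^{\rm sp}$. ∎

### Proof of Corollary 2.3

By part 1, $A(\mathcal D)$ is finite-dimensional exactly when $\Gamma$ is finite and $\mathfrak g=\mathfrak g_{\rm odd}$ is finite-dimensional. The bracket then vanishes by parity, and $\mathfrak g$ acts as zero on $W$ by Lemma 3.3. So $J$-invariance of $r$ is just $\Gamma$-invariance, and $\dim U(\mathfrak g)=2^{\dim\mathfrak g}$. Now apply Theorem 2.2. ∎

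## 8. Consequences and examples

The first corollary locates Masuoka's algebras in the classification. Theorem 2.2(3) then solves their isomorphism problem.

**Corollary 8.1.** $(A(\mathcal D),R_{\mathcal D})$ is minimal if and only if $\Gamma=N$ and the first and second legs of $r$ together span $\mathfrak g$.

*Proof.* Put $\mathfrak g'=U+\zeta(U^*)$. It is an abelian subalgebra by Lemma 3.3. By Lemma 5.1(b), the legs of $R_{\mathcal D}$ generate the Hopf subalgebra $A(N,R_0,\mathfrak g',W,r)$. Compare the decompositions in Theorem 2.2(1). ∎

**Corollary 8.2.**

(a) Let $A=A^{\rm sp}$. Each nonempty fibre of the map $R\mapsto R_0$ on the R-matrices of $A$ is in bijection, through $r$, with the vector space of $J$-invariant elements of $\mathfrak g_{\rm odd}\otimes\mathfrak g_{\rm odd}$.

(b) A pointed Hopf algebra of odd dimension has only finitely many R-matrices.

(c) In each finite dimension, only finitely many pointed Hopf algebras, up to isomorphism, admit an R-matrix.

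*Proof.* The spaces (11) depend only on $A$ and $R_0$. By (14), so does the identification $W^*\cong W^-$. Hence neither the Hopf algebra $A(\mathcal D)$ nor the isomorphism $\iota$ depends on $r$. Formula (5) gives an R-matrix for each admissible $r$, and the proof of part 3 recovers $R_0$ and $r$ from it. This proves (a).

In odd dimension $\mathfrak g=0$, and a finite group algebra has finitely many R-matrices. This gives (b).

For (c), the dimension bounds $|\Gamma|$, $\dim\mathfrak g$ and $\dim W$. So there are finitely many tuples $(\Gamma,R_0,\mathfrak g,W)$ up to isomorphism. ∎

Recall that a finite-dimensional $(A,R)$ is *factorizable* if the first legs of $R_{21}R$ fill $A$.

**Corollary 8.3.** A finite-dimensional quasitriangular pointed Hopf algebra is factorizable if and only if $\Gamma=N$ and the form $\rho(\chi,\psi)\rho(\psi,\chi)$ is nondegenerate. In that case $\Gamma$ is abelian, $\mathfrak g=0$, and $(A,R)\cong(\mathfrak u(k\Gamma,W),R_W)$.

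*Proof.* By the presentation, there is an algebra map $\pi:A\to k[\Gamma/N_0]$ that extends the quotient map on $\Gamma$ and kills $\mathfrak g$, $W$ and $W^*$. By (1) and (5),
$$(\pi\otimes \mathrm{id})(R_{21}R)=\sum_\psi\pi(M_\psi)\otimes e_\psi=1\otimes1 .$$
So factorizability forces $\Gamma=N_0$. This means that $\Gamma=N$ and $M:\widehat N\to N$ is bijective, which is the stated condition.

Conversely, assume the condition. Only the trivial character is transparent, so $\mathfrak g=0$. Since $\sum_\psi\rho(\chi,\psi)e_\psi=K_\chi$, multiplying out gives
$$R_{21}R=\sum_{i,j,\chi}b_ie_\chi f^j\otimes L_\chi^{-1}f^ib_jK_\chi .$$
The first factors span $A$ by (2) and (3), and there are $\dim A$ of them. The second factors are nonzero multiples of the basis elements $f^ib_jM_\chi$. Both families are therefore bases, so $A$ is factorizable. ∎

**Example 8.4.** For $R=1\otimes1$ we have $N=1$, $W=0$ and $r=0$. The list then consists of the Cartier–Kostant algebras $U(\mathfrak g)\#k\Gamma$.

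For a noncocommutative example, let $\Gamma\subset GL_2(k)$ contain the group $N$ of scalar cube roots of unity. Let $W=k^2$, of weight $\psi$, and let $\rho(\psi,\psi)$ be a primitive cube root of unity. Then $W$ has Cartan type $A_2$ and $\dim\mathfrak B(W)=27$. Any $\Gamma$-stable Lie subalgebra $\mathfrak g\subset\mathfrak{gl}_2$ gives a datum with $r=0$. For $\mathfrak g=0$ and $\Gamma$ finite, the dimension is $729\,|\Gamma|$.

**Example 8.5 (part 4 fails in infinite dimension).** Let $\Gamma=\{1,g\}$ have its nontrivial R-matrix. Let $\mathfrak g=kh\oplus kx$, with $h$ even, $x$ odd, $[h,x]=x$ and $[x,x]=0$. The subalgebra $T\subset J$ generated by $g,x$ is Sweedler's Hopf algebra, and $J=\bigoplus_iTh^i$.

Put $\omega=xg\otimes x$. Then $1\otimes1+\omega$ is a Drinfeld twist of $T$, of the kind used in [AEG]. Twisting $J$ by it gives a quasitriangular Hopf algebra $A$. The coproduct on $T$ is unchanged, and
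$$\Delta h=h\otimes1+1\otimes h-2\omega .$$
The algebra $A$ is generated by the subcoalgebra $T+kh$, whose coradical is $k\Gamma$. So $A$ is pointed.

Suppose that $\sum_{i\le n}t_ih^i\in P_\gamma(A)$, with $t_i\in T$, $t_n\ne0$ and $n\ge1$. Comparing the terms of top degree in $h$ gives $n=1$, $t_1\in k^\times$ and $\gamma=1$. Then
$$\Delta t_0-t_0\otimes1-1\otimes t_0=2t_1\omega .$$
This is impossible, since the left side has degree at most $1$ in $x$ and the right side has degree $2$. Hence $A^{\rm sp}=T\ne A$.

## References

[AEG] N. Andruskiewitsch, P. Etingof, S. Gelaki, *Triangular Hopf algebras with the Chevalley property*, Michigan Math. J. 49 (2001).

[AS1] N. Andruskiewitsch, H.-J. Schneider, *Pointed Hopf algebras*, in New Directions in Hopf Algebras, MSRI Publ. 43 (2002).

[AS2] N. Andruskiewitsch, H.-J. Schneider, *On the classification of finite-dimensional pointed Hopf algebras*, Ann. of Math. 171 (2010).

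[An] I. Angiono, *On Nichols algebras of diagonal type*, J. reine angew. Math. 683 (2013); arXiv:1104.0268.

[BN] C.-G. Bontea, D. Nikshych, *Pointed braided tensor categories*, arXiv:1701.00510.

[Da] A. Davydov, *Quasitriangular structures on cocommutative Hopf algebras*, arXiv:q-alg/9706007.

[Dr] V. Drinfeld, *Quantum groups*, Proc. ICM Berkeley 1986.

[EG] P. Etingof, S. Gelaki, *The classification of finite-dimensional triangular Hopf algebras over an algebraically closed field of characteristic 0*, Mosc. Math. J. 3 (2003).

[Ge] S. Gelaki, *Some properties and examples of triangular pointed Hopf algebras*, Math. Res. Lett. 6 (1999).

[Gr] M. Graña, *A freeness theorem for Nichols algebras*, J. Algebra 231 (2000).

[H1] I. Heckenberger, *The Weyl groupoid of a Nichols algebra of diagonal type*, Invent. Math. 164 (2006); arXiv:math/0411477.

[H2] I. Heckenberger, *Classification of arithmetic root systems*, Adv. Math. 220 (2009).

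[HL] H.-L. Huang, G. Liu, *On quiver-theoretic description for quasitriangularity of Hopf algebras*, arXiv:0910.2009.

[LO] S. Lentner, T. Ohrmann, *Factorizable R-matrices for small quantum groups*, SIGMA 13 (2017).

[Mj] S. Majid, *Double-bosonization of braided groups and the construction of $U_q(\mathfrak g)$*, Math. Proc. Cambridge Philos. Soc. 125 (1999); arXiv:q-alg/9511001.

[Ma] A. Masuoka, *On minimal quasitriangular pointed Hopf algebras*, J. Math. Sci. Univ. Tokyo 16 (2009), 545–576.

[Mo] S. Montgomery, *Hopf Algebras and Their Actions on Rings*, CBMS 82, AMS, 1993.

[Ne] A. Nenciu, *Quasitriangular pointed Hopf algebras constructed by Ore extensions*, Algebr. Represent. Theory 7 (2004).

[PV] F. Panaite, F. Van Oystaeyen, *Quasitriangular structures for some pointed Hopf algebras of dimension $2^n$*, Comm. Algebra 27 (1999).

[Ra] D. Radford, *Minimal quasitriangular Hopf algebras*, J. Algebra 157 (1993).

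[Sc] M. Scheunert, *Generalized Lie algebras*, J. Math. Phys. 20 (1979).
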